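\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\near}[1]{\lfloor #1\rceil}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\FP}{FP}

\begin{document}

\title[Infinite sums and products]{The infinite sums and products problem\\ in $\Q$, $\R$ and $\CC$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite colouring of the complex numbers under which no infinite set has all of its finite sums and finite products in one colour. By restriction, this gives a negative solution to the infinite sums and products problem for the rationals and for the reals, left open by Bergelson, Hindman and Leader~\cite{BHL} and by Hindman, Ivan and Leader~\cite{HIL}. For bounded sets we show that pairwise sums and products already suffice. For arbitrary sets of rationals, it suffices to consider the elements of the set together with their pairwise sums and products.
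\end{abstract}

\maketitle

\section{Introduction}

This paper is about the {\bf infinite sums and products problem}: given a finite colouring of a number system, must there be an infinite set $X$ such that $\FS(X)\cup\FP(X)$ is monochromatic? Here $\FS(X)$ and $\FP(X)$ are the sets of sums and of products of the non-empty finite subsets of $X$. For either operation alone, such an $X$ is provided by Hindman's theorem~\cite{H74}. For both at once, Hindman~\cite{H84} showed that the answer over $\N$ is negative. If one only asks for a finite $X$ of prescribed size, the answer over $\Q$ is positive, by work of Bowen and Sabok~\cite{BS} (size two) and Alweiss~\cite{Alweiss} (all sizes), and a recent preprint~\cite{OpenAI} obtains the same conclusion over $\N$. There was also reason to hope for infinite sets in larger number systems: Bergelson, Hindman and Leader~\cite{BHL} proved that the answer is positive for every {\it measurable} colouring of $\R$, although it is negative for the dyadic rationals. For arbitrary colourings of $\Q$ and of $\R$ the problem has remained open, see~\cite[Section 1]{HIL} and, for $\Q$, also~\cite{DLMRV}.

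The strongest previous results are due to Hindman, Ivan and Leader~\cite{HIL}. They found a colouring of $\Q$ that rules out every infinite set whose denominators involve only finitely many primes~\cite[Sections 5 and 7]{HIL}, and a colouring of the positive reals that rules out every infinite set which is bounded and bounded away from zero~\cite[Section 4]{HIL}. In the bounded cases they need only pairwise sums and products. We remove all of these restrictions on the set. Theorem~\ref{thm:main} below gives one finite colouring of $\CC$ for which $\FS(X)\cup\FP(X)$ is never monochromatic when $X$ is infinite; in particular, the problem has a negative answer over both $\Q$ and $\R$. Theorem~\ref{thm:bounded} rules out all bounded infinite subsets of $\CC$ using only pairwise sums and products. Theorem~\ref{thm:rationals} shows that over $\Q$ even the infinite version of the pattern $\{x,y,x+y,xy\}$ fails.

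Our starting point is the proof by Corona-Garc\'{\i}a, Fern\'andez-Bret\'on and Ramos-Garc\'{\i}a~\cite{CFR} that a $\Z$-Ramsey ultrafilter yields a P-point. It uses the positions $\lambda$ and $\mu$ of the lowest and highest non-zero binary digits, in two steps. A first colouring separates these positions for different summands~\cite[Lemma 4.4]{CFR}, so that $\lambda$ of a sum can be made to remember an early summand while $\mu$ remembers a late one. A second colouring then compares the two~\cite[Theorem 4.6]{CFR}. Arguments of this kind go back to Blass and Hindman~\cite{BH}. We apply the two steps to logarithms. A closely related argument with exponents appears in~\cite[Sections 2 and 3]{HIL}, and our Lemma~\ref{lem:compare} is a variant of it.

A mere comparison does not handle sequences of rationals that tend to $0$ while new primes keep entering their denominators (cf.~\cite[Section 6]{HIL}). The main new step is to let the early term $x$ decide {\it what to measure} about the late term $y$. From either of $x+y$ and $xy$ we recover the same multiplicative character $\chi$, which takes a value far from $0$ at $x$. We then build a circle-valued function $\theta$, depending only on $\chi$, such that $\theta(xy)-\theta(x+y)$ is close to $\chi(x)$. Two auxiliary devices are borrowed. Colouring the circle so as to force convergence to $0$ is familiar from the study of strongly summable ultrafilters~\cite{HPS}. Singling out a closest pair in a finite support is in the spirit of the additive colourings of $\R$ by Komj\'ath~\cite{Komjath} and by Soukup and Weiss~\cite{SW}.

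Section 2 fixes notation and sets up some colourings of $\Z$, $\R$ and the circle. Section 3 contains the two mechanisms by which we distinguish a sum from a product. In Section 4 we construct the functions $\theta$ on countable fields. Section 5 deals with bounded sets of complex numbers, and Section 6 deals with unbounded ones, completes the proofs and poses a question.

\section{Preliminaries}

We work in $\mathsf{ZFC}$, and all colourings have finitely many colours. The {\bf product} of finitely many colourings of a set assigns to each point the tuple of its colours.

\begin{definition}
Let $c$ be a colouring of $\CC$. A sequence $(x_n)_{n<\omega}$ is {\bf $c$-homogeneous} if its terms are distinct non-zero complex numbers and all the numbers $x_n+x_m$ and $x_nx_m$, for $n<m$, have one and the same colour.
\end{definition}

Homogeneity passes to subsequences, and from a product of colourings to each factor. Whenever we pass to a subsequence, we index it again by $\omega$.

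We write $\T=\R/\Z$, and $\|u\|$ for the distance from $u\in\T$ to $0$. For $t\in\R$ we put $\|t\|=\|t+\Z\|$ and $\near{t}=\lfloor t+1/2\rfloor$. If $a$ is a non-zero integer, $\lambda(a)$ is the exponent of $2$ in $a$. We define
\[
 \Lambda(t)=\lambda(\near{t})\quad(t\in\R),\qquad \ell(x)=\log_2|x|\quad(x\in\CC),
\]
with the conventions $\lambda(0)=0$ and $\ell(0)=0$. The first lemma is the argument of~\cite[Lemma 4.4]{CFR}; it also occurs in~\cite[Section 2]{HIL}.

\begin{lemma}\label{lem:lambda}
There is a colouring $d_\Z$ of $\Z$, in which $\{0\}$ is a colour class, such that $\lambda(a)\neq\lambda(b)$ whenever $a,b$ are non-zero and $a,b,a+b$ have the same colour.
\end{lemma}

\begin{proof}
Give $0$ its own colour, and give $2^lq$, with $q$ odd, the colour $(l\bmod 2,\,q\bmod 4)$. If $a,b$ have the same colour and $\lambda(a)=\lambda(b)=l$, then their odd parts add up to $2$ modulo $4$. So $\lambda(a+b)=l+1$, and $a+b$ has a different colour.
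\end{proof}

\begin{lemma}\label{lem:doubling}
For $G\in\{\R,\T\}$ there is a colouring $d_G$ of $G$ such that, if $u$ and $2u$ lie in the closure of the same colour class, then $u=0$.
\end{lemma}

\begin{proof}
In $\R$, give $0$ its own colour and colour $t\neq0$ by $\lfloor 2\log_2|t|\rfloor\bmod 4$. If $t\neq0$ is in the closure of class $j$, then $2\log_2|t|\in[j,j+1]+4\Z$. Doubling $t$ adds $2$ to this quantity, and so takes it out of that set.

In $\T$, identify $\{u\mid\|u\|<1/8\}$ with $(-1/8,1/8)$ and colour it by $d_\R$; these classes are as required by the previous paragraph. Cut the rest of $\T$ into finitely many arcs of length less than $1/8$, each with a new colour. If $u$ and $2u$ were in the closure of one such arc, we would have $1/8\leq\|u\|=\|2u-u\|<1/8$.
\end{proof}

\begin{definition}
A sequence $(t_n)$ of reals is {\bf separated} if $\|t_n\|<1/4$ and $\near{t_n}\neq0$ for all $n$, and $\Lambda(t_n)$ is strictly increasing.
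\end{definition}

If $(t_n)$ is separated and $n<m$, then $\near{t_n+t_m}=\near{t_n}+\near{t_m}$. Moreover,
\begin{equation}\label{eq:separated}
 \Lambda(t_n+t_m)=\Lambda(t_n),\qquad\text{and}\qquad \Lambda(t)=\Lambda(t_n)\ \text{ whenever }|t-t_n|<1/4.
\end{equation}
From now on, $e$ denotes the colouring of $\R$ given by $e(t)=(d_\T(t+\Z),\,d_\Z(\near{t}))$.

\begin{lemma}\label{lem:separate}
Let $(t_n)$ and $(t_n')$ be sequences of reals with $|t_n|\to\infty$ and $t_n'-t_n\to0$. Suppose that all the $t_n'$ and all the $t_n+t_m$, for $n<m$, have the same colour under $e$. Then $\|t_n\|\to0$, and $(t_n)$ has a separated subsequence.
\end{lemma}

\begin{proof}
Suppose that $t_{n_i}+\Z\to u$ in $\T$ along some subsequence. Then $t'_{n_i}+\Z\to u$ and $t_{n_i}+t_{n_{i+1}}+\Z\to2u$, so $u=0$ by Lemma~\ref{lem:doubling}. By compactness, $\|t_n\|\to0$. Hence, for all large $n$ and all $m>n$, we have $\near{t_n'}=\near{t_n}\neq0$ and $\near{t_n+t_m}=\near{t_n}+\near{t_m}$. By Lemma~\ref{lem:lambda}, the numbers $\Lambda(t_n)$ are pairwise distinct from some point on, and the conclusion follows.
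\end{proof}

\section{Two ways of telling a sum from a product}

Both mechanisms in this section work by fixing $n$, letting $m\to\infty$, and showing that $x_n+x_m$ and $x_nx_m$ eventually get different colours. Before describing them, we put bounded sequences in a convenient form.

\begin{definition}
A sequence $(x_n)$ of distinct non-zero complex numbers is {\bf normal} if $x_n\to0$ and $(\ell(x_n))$ is separated.
\end{definition}

Every subsequence of a normal sequence is normal.

\begin{lemma}\label{lem:normal}
There is a colouring $c_0$ of $\CC$ such that every bounded $c_0$-homogeneous sequence has a normal subsequence.
\end{lemma}

\begin{proof}
Regard the argument as a continuous homomorphism $\arg\colon\CC^\times\to\T$. Give $0$ its own colour and, for $x\neq0$, let
\[
 c_0(x)=\bigl(d_\R(\ell(x/4)),\ d_\T(\arg x),\ d_\R(|x-4|),\ e(\ell(x))\bigr).
\]
Let $(x_n)$ be bounded and $c_0$-homogeneous. Its pairwise products are non-zero, and hence so are its pairwise sums. We may assume that $x_n\to\zeta$ for some $\zeta\in\CC$.

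Suppose that $\zeta\neq0$. We have $x_n+x_{n+1}\to2\zeta$ and $x_nx_{n+1}\to\zeta^2$, while
\[
 \ell(\zeta^2/4)=2\ell(2\zeta/4)\qquad\text{and}\qquad\arg(\zeta^2)=2\arg(2\zeta).
\]
By Lemma~\ref{lem:doubling}, the first two coordinates of $c_0$ force $\ell(\zeta/2)=0$ and $\arg\zeta=0$, that is, $\zeta=2$. Fix $n$ with $x_n\neq2$. As $m\to\infty$, we get $|x_n+x_m-4|\to|x_n-2|$ and $|x_nx_m-4|\to2|x_n-2|$, which the third coordinate forbids.

So $x_n\to0$. Let $t_n=\ell(x_n)$, and for each $n$ choose $m(n)>n$ so large that $t_n'=\ell(x_n+x_{m(n)})$ is within $2^{-n}$ of $t_n$. Since $t_n+t_m=\ell(x_nx_m)$, the fourth coordinate allows us to apply Lemma~\ref{lem:separate}.
\end{proof}

The first mechanism compares two quantities. One of them remembers the early term of a product and forgets the early term of a sum, and the other does the opposite.

\begin{lemma}\label{lem:compare}
For any functions $W\colon\CC\to\R$ and $g\colon\CC\to[0,\infty)$, there is a colouring $c_{W,g}$ of $\CC$ such that no $c_{W,g}$-homogeneous sequence $(x_n)$ satisfies all of the following:
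\begin{enumerate}[(a)]
 \item $W(x_n)\to\infty$, and $W(x_nx_m)=W(x_n)+W(x_m)$ for $n<m$;
 \item for each $n$, $\lim_m\bigl(W(x_n+x_m)-W(x_m)\bigr)=0$;
 \item for each $n$, $\lim_m g(x_nx_m)=0$ and $\liminf_m g(x_n+x_m)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the colour of $x$ record $e(W(x))$, and also whether or not
\begin{equation}\label{eq:compare}
 g(x)>2^{-\Lambda(W(x))}.
\end{equation}
Suppose that $(x_n)$ is homogeneous and satisfies (a)--(c). Apply Lemma~\ref{lem:separate} to $t_m=W(x_m)$ and $t_m'=W(x_0+x_m)$, for $m\geq1$. As (a)--(c) pass to subsequences, we may assume that $(W(x_n))$ is separated. Fix $n$. By (a), (b) and~\eqref{eq:separated}, for all large $m$,
\[
 \Lambda(W(x_n+x_m))=\Lambda(W(x_m))\qquad\text{and}\qquad\Lambda(W(x_nx_m))=\Lambda(W(x_n)).
\]
The first quantity tends to infinity with $m$, and the second does not depend on $m$. By (c), for large $m$ the inequality~\eqref{eq:compare} holds at $x_n+x_m$ and fails at $x_nx_m$, a contradiction.
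\end{proof}

For the second mechanism, consider the homomorphisms
\[
 \chi_k\colon\CC^\times\to\T,\qquad\chi_k(x)=\frac{\ell(x)}{2^{k+1}}+\Z\qquad(k<\omega).
\]

\begin{definition}
A family $\Theta=(\theta_k)_{k<\omega}$ of functions $\theta_k\colon\CC\to\T$ {\bf tracks} the sequence $(x_n)$ if there is an $n$ such that, for every $k$,
\[
 \lim_{m\to\infty}\bigl(\theta_k(x_nx_m)-\theta_k(x_n+x_m)\bigr)=\chi_k(x_n).
\]
\end{definition}

Although $\Theta$ has infinitely many members, four colours are enough to exploit it, because the sum and the product agree on which member to consult.

\begin{lemma}\label{lem:track}
For every such family $\Theta$ there is a colouring $c_\Theta$ of $\CC$ such that $\Theta$ tracks no normal $c_\Theta$-homogeneous sequence.
\end{lemma}

\begin{proof}
Let $c_\Theta(x)$ be the $i<4$ for which $\theta_{\Lambda(\ell(x))}(x)$ lies in the arc $[i/4,(i+1)/4)$. Let $(x_n)$ be normal and $c_\Theta$-homogeneous, fix any $n$, and put $k=\Lambda(\ell(x_n))$. Then $\ell(x_n)=2^kq+\varepsilon$ with $q$ odd and $|\varepsilon|<1/4$, so
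\[
 \|\chi_k(x_n)\|=\left\|\frac12+\frac{\varepsilon}{2^{k+1}}\right\|>\frac38.
\]
On the other hand, $\ell(x_nx_m)=\ell(x_n)+\ell(x_m)$, and $\ell(x_n+x_m)\to\ell(x_n)$ as $m\to\infty$. By~\eqref{eq:separated}, for all large $m$ we have
\[
 \Lambda(\ell(x_nx_m))=k=\Lambda(\ell(x_n+x_m)).
\]
Homogeneity now gives $\|\theta_k(x_nx_m)-\theta_k(x_n+x_m)\|<1/4$ for all large $m$. These differences therefore cannot converge to $\chi_k(x_n)$.
\end{proof}

\section{Tracking sequences in a countable field}

We now show how to track every sequence in a countable field that eventually leaves each finitely generated subring. In $\Q$, this means that the largest prime in the denominator tends to infinity. A {\bf character} of an abelian group is a homomorphism into $\T$.

\begin{lemma}\label{lem:characters}
Let $G$ be a countable abelian group, written multiplicatively, and let $\chi$ be a character of $G$. One can assign to each subgroup $H\leq G$ a character $\chi^H$ of $G$, vanishing on $H$, with the following property. If $(H_m)$ is a sequence of subgroups and each $a\neq1$ belongs to only finitely many $H_m$, then $\chi^{H_m}(a)\to\chi(a)$ for all $a\in G$.
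\end{lemma}

\begin{proof}
The group $\widehat G$ of characters is compact and metrizable under pointwise convergence. Fix a compatible metric. Let $H^\perp$ be the closed subgroup of characters vanishing on $H$, and let $\chi^H$ be a point of $H^\perp$ nearest to $\chi$.

Given $(H_m)$ as in the statement, let $\nu_m$ and $\nu$ be the Haar probability measures of $H_m^\perp$ and $\widehat G$. The characters of $G/H_m$ separate points, so for $a\in G$,
\[
 \int\exp(2\pi i\,\psi(a))\,d\nu_m(\psi)=
 \begin{cases}1&\text{if }a\in H_m,\\0&\text{otherwise.}\end{cases}
\]
For each $a$ this is eventually equal to the corresponding integral against $\nu$. By the Stone--Weierstrass theorem, $\nu_m\to\nu$ weakly. Since $\nu$ gives positive measure to every non-empty open set, each neighbourhood of $\chi$ meets $H_m^\perp$ for all large $m$. Thus $\chi^{H_m}\to\chi$.
\end{proof}

\begin{proposition}\label{prop:countable}
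Let $K$ be a countable subfield of $\CC$ and let $\chi$ be a character of $K^\times$. There is a function $\theta=\theta_{K,\chi}\colon K\to\T$ with the following property. If $(x_m)$ is a sequence in $K$ with only finitely many terms in each finitely generated subring of $K$, then for all $a\in K^\times$ and $b\in K$,
\[
 \lim_{m\to\infty}\bigl(\theta(ax_m)-\theta(b+x_m)\bigr)=\chi(a).
\]
\end{proposition}

\begin{proof}
Enumerate $K^\times$ as $\{a_i\mid i<\omega\}$. Let $R_j=\Z[a_i,a_i^{-1}\mid i<j]$, and let $U_j$ be the group of units of $R_j$. The rings $R_j$ increase to $K$, and the groups $U_j$ increase to $K^\times$. For $x\in K\setminus R_0$, let $\mu(x)$ be the $j$ such that $x\in R_{j+1}\setminus R_j$; this plays the role of the highest digit. Take the characters $\chi^H$ from Lemma~\ref{lem:characters} with $G=K^\times$.

The group $U_j$ acts by multiplication on the additive quotient $K/R_j$. For each $j$, choose a base point in each orbit. As $U_j$ is abelian, all points of an orbit have the same stabilizer. Given $x\in K\setminus R_0$, put $j=\mu(x)$, let $o$ be the base point of the orbit of $x+R_j$, and let $H(x)\leq U_j$ be its stabilizer. Write $x+R_j=u\cdot o$ with $u\in U_j$, and define
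\[
 \theta(x)=\chi^{H(x)}(u).
\]
This is well defined, because $u$ is unique modulo $H(x)$. On $R_0$ let $\theta=0$.

Suppose that $\mu(x)=j$, $a\in U_j$ and $b\in R_j$. Then $\mu(b+x)=\mu(ax)=j$. Moreover, $b+x$ has the same class as $x$ in $K/R_j$, and the class of $ax$ is $au\cdot o$. Hence
\begin{equation}\label{eq:equivariant}
 \theta(ax)-\theta(b+x)=\chi^{H(x)}(a).
\end{equation}

Now let $(x_m)$ be as in the statement. Then $j_m=\mu(x_m)$ is defined for large $m$ and tends to infinity. So for fixed $a$ and $b$, equation~\eqref{eq:equivariant} holds at $x=x_m$ for all large $m$. If $u\in K^\times$ and $u\neq1$, then $u-1\in U_{j_m}$ for all large $m$. Since $x_m\notin R_{j_m}$, this gives $(u-1)x_m\notin R_{j_m}$, and so $u\notin H(x_m)$. By Lemma~\ref{lem:characters}, $\chi^{H(x_m)}(a)\to\chi(a)$.
\end{proof}

\section{A colouring with no bounded homogeneous sequence}

Two kinds of bounded sequences remain: those that keep moving to different countable subfields of $\CC$, and those that stay in a finitely generated ring. We track the former using derivations, and we apply Lemma~\ref{lem:compare} to the latter.

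Let $B$ be a maximal algebraically independent subset of $[0,1]$; it is a transcendence basis of $\CC$ over $\Q$. For finite $S\subseteq B$, let $K_S$ be the algebraic closure of $\Q(S)$ in $\CC$, which is a countable field. For $s\in B$, the partial derivative with respect to $s$ extends uniquely from $\Q(B)$ to a derivation $\partial_s$ of $\CC$. The {\bf support} of $x\in\CC$ is
\[
 S(x)=\{s\in B\mid\partial_sx\neq0\}.
\]

This set is finite, and $x\in K_{S(x)}$. Indeed, take a minimal finite $S$ with $x\in K_S$, and recall that the kernel of a derivation of $\CC$ is an algebraically closed subfield. If $s\notin S$, then $\partial_s$ vanishes on $K_S$. If $s\in S$, then by minimality and the exchange property, $s$ is algebraic over $\Q(S\setminus\{s\})(x)$, so $\partial_sx=0$ would imply $\partial_ss=0$. Thus $S(x)=S$.

By additivity and the Leibniz rule, for non-zero $x$ and $y$ we have
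\begin{equation}\label{eq:supports}
\begin{aligned}
 S(x)\mathbin{\triangle}S(y)&\subseteq S(x+y)\cap S(xy),\\
 S(x+y)\cup S(xy)&\subseteq S(x)\cup S(y).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:nocancel}
Let $(x_n)$ be a sequence in $\CC^\times$, and suppose that $A\subseteq S(x_n)$ for all $n$. After passing to a subsequence, $A\subseteq S(x_n+x_m)\cap S(x_nx_m)$ for all $n<m$.
\end{lemma}

\begin{proof}
Partition $\CC^\times$ into two sets $P$ and $-P$. Two numbers from the same piece never add up to $0$. Since $A$ is finite, we may assume that for each $s\in A$ the piece containing $\partial_sx_n$ is independent of $n$, and likewise for $\partial_sx_n/x_n$. Then $\partial_s(x_n+x_m)\neq0$, and $\partial_s(x_nx_m)=x_nx_m(\partial_sx_n/x_n+\partial_sx_m/x_m)\neq0$.
\end{proof}

Order the two-element subsets of $[0,1]$ by the distance between their elements, breaking ties by the smaller element. For a finite $S\subseteq B$ with $|S|\geq2$, the {\bf closest pair} $\pi(S)$ is its first two-element subset in this order, and $\delta(S)$ is the distance between the elements of $\pi(S)$. Put $\delta(S)=1$ if $|S|<2$. Observe that
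\begin{equation}\label{eq:closest}
 \pi(S)\subseteq S'\subseteq S\quad\text{implies}\quad\pi(S')=\pi(S).
\end{equation}

\begin{lemma}\label{lem:closest}
Let $(x_n)$ be a sequence in $\CC^\times$ whose supports are pairwise distinct. After passing to a subsequence, for all large $m$ the pairs $\pi(S(x_0+x_m))$ and $\pi(S(x_0x_m))$ are defined, equal, and not contained in $S(x_0)$.
\end{lemma}

\begin{proof}
Write $S_n=S(x_n)$. By~\eqref{eq:supports} and~\eqref{eq:closest}, it is enough to arrange that for all large $m$ the pair $\Pi_m=\pi(S_0\cup S_m)$ is defined and satisfies
\begin{equation}\label{eq:goal}
 \Pi_m\nsubseteq S_0\qquad\text{and}\qquad\Pi_m\subseteq S(x_0+x_m)\cap S(x_0x_m).
\end{equation}
If $\Pi_m$ is contained in neither $S_0$ nor $S_m$, then it has one point in $S_0\setminus S_m$ and one in $S_m\setminus S_0$, and~\eqref{eq:goal} follows from~\eqref{eq:supports}. Passing to a subsequence, we are in one of two cases.

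\smallskip
\noindent{\bf Case 1: $\delta(S_n)\geq\varepsilon>0$ for all $n$.} The sizes of the $S_n$ are bounded, so we may assume that they all equal some $r\geq1$. By compactness of $[0,1]^r$, we may also assume that the $i$-th elements of $S_0$ and $S_m$ differ by less than $\varepsilon$, for all $i$ and $m$. For $m>0$ we have $S_m\neq S_0$, and so $S_0\cup S_m$ has two distinct points at distance less than $\varepsilon$. Thus $\Pi_m$ is contained in neither $S_0$ nor $S_m$.

\smallskip
\noindent{\bf Case 2: $\delta(S_n)\to0$.} We may assume that $\pi(S_n)=\{p_n,q_n\}$ is defined for all $n$, and that each of the sequences $(p_n)$ and $(q_n)$ is either constant or injective. Let $A$ be the set of values of those that are constant, and pass to a subsequence as in Lemma~\ref{lem:nocancel}. For large $m$ we have $\delta(S_m)<\delta(S_0)$, whence $\Pi_m\nsubseteq S_0$, and we also have $\pi(S_m)\subseteq A\cup(S_m\setminus S_0)$. If $\Pi_m\nsubseteq S_m$, we are done as above. Otherwise $\Pi_m=\pi(S_m)$ by~\eqref{eq:closest}, and~\eqref{eq:goal} follows from Lemma~\ref{lem:nocancel} and~\eqref{eq:supports}.
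\end{proof}

\begin{corollary}\label{cor:moving}
There are families $\Theta^0$ and $\Theta^1$ such that every sequence in $\CC^\times$ with pairwise distinct supports has a subsequence tracked by one of them.
\end{corollary}

\begin{proof}
If $\pi(S(x))=\{s_0,s_1\}$ with $s_0<s_1$, let $\theta^i_k(x)=\chi_k(\partial_{s_i}x)$. If $|S(x)|<2$, let $\theta_k^i(x)=0$. Take a subsequence as in Lemma~\ref{lem:closest}. Keeping $x_0$ and thinning out the other terms, we find an $i<2$ such that, for every $m>0$, the element $s=s_i$ of the common closest pair lies outside $S(x_0)$. Then $\partial_s(x_0+x_m)=\partial_sx_m\neq0$ and $\partial_s(x_0x_m)=x_0\,\partial_sx_m$. Therefore $\theta_k^i(x_0x_m)-\theta_k^i(x_0+x_m)=\chi_k(x_0)$ for all $k$ and all $m>0$.
\end{proof}

We turn to finitely generated rings. To each finite $S\subseteq B$ we attach a field $F_S$, with algebraic closure $K_S$, and a list of {\bf basic} absolute values on $F_S$.
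\begin{itemize}
 \item If $S=\emptyset$, let $F_S=\Q$, with the usual absolute value and the $p$-adic ones.
 \item Otherwise, let $s=\max S$, let $E_S=K_{S\setminus\{s\}}$, and let $F_S$ be the rational function field $E_S(s)$. Its basic absolute values are $f\mapsto2^{-\operatorname{ord}_p(f)}$, for $p\in E_S\cup\{\infty\}$. They are non-archimedean, discrete, and trivial on $E_S$.
\end{itemize}

We use the following standard facts, see~\cite[Chapters II and III]{Neukirch}. Absolute values extend to algebraic extensions. If $L$ is a finite extension of $F_S$, each basic absolute value has only finitely many extensions to $L$, and these are non-archimedean and discrete if the basic one is. If $S=\emptyset$, the product formula $\prod_v|x|_v^{n_v}=1$ holds for $x\in L^\times$, where $v$ runs over all these extensions and the local degrees $n_v$ are positive integers.

Let $\mathcal V_S$ be the set of absolute values on $K_S$ that extend a basic one, and define
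\[
 W(x)=\log_2\sup\bigl(\{1\}\cup\{|x|_v\mid v\in\mathcal V_{S(x)}\}\bigr)\qquad(x\in\CC).
\]
Suppose that $R=\Z[r_1,\ldots,r_j]\subseteq K_S$, and put $L=F_S(r_1,\ldots,r_j)$. Let $V_R$ consist of the restrictions to $L$ of those $v\in\mathcal V_S$ that are archimedean or satisfy $|r_i|_v>1$ for some $i$. If $v$ is non-archimedean and $|r_i|_v>1$, then some coefficient of the minimal polynomial of $r_i$ over $F_S$ has absolute value greater than $1$. This happens for only finitely many basic absolute values, so $V_R$ is finite. All remaining $v$ are bounded by $1$ on $R$. Hence
\begin{equation}\label{eq:house}
 2^{W(x)}=\max\bigl(\{1\}\cup\{|x|_v\mid v\in V_R\}\bigr)\qquad\text{if }x\in R\text{ and }S(x)=S.
\end{equation}
Taking $R=\Z[x]$, we see in particular that $W(x)$ is always finite.

\begin{lemma}\label{lem:ring}
Let $(x_n)$ be a normal $(d_\R\circ W)$-homogeneous sequence in a finitely generated subring $R$ of $K_S$. Suppose that all the $x_n$, and all the $x_n+x_m$ and $x_nx_m$ for $n<m$, have support $S$. Then some subsequence satisfies conditions (a)--(c) of Lemma~\ref{lem:compare}, with this $W$ and with $g(x)=|x|$.
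\end{lemma}

\begin{proof}
We first arrange that $W(x_n)>0$ for all $n$. If $S=\emptyset$, the product formula gives $\prod_{v\in V_R}|x_n|_v^{n_v}\geq1$. The usual absolute value of $\CC$ restricts to a member of $V_R$, and $x_n\to0$. So in this case $W(x_n)\to\infty$, and we need only discard finitely many terms.

If $S\neq\emptyset$, then $x_n$ does not belong to the algebraically closed field $E_S$, because its support is $S$. So its minimal polynomial over $F_S$ has a coefficient outside $E_S$, and this coefficient has a pole $p$. Let $v\in\mathcal V_S$ extend the absolute value at $p$. By the ultrametric inequality, some root of the polynomial has $v$-value greater than $1$. This root is $\sigma(x_n)$ for an automorphism $\sigma$ of $K_S$ over $F_S$, and $x\mapsto|\sigma(x)|_v$ belongs to $\mathcal V_S$. Thus $W(x_n)>0$.

Since $V_R$ is finite, we may now assume that a single $v\in V_R$ satisfies $2^{W(x_n)}=|x_n|_v$ for all $n$. The maximum in~\eqref{eq:house} for $x_nx_m$ is then also attained at $v$, and so
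\[
 W(x_nx_m)=W(x_n)+W(x_m)\qquad(n<m).
\]

To finish (a), we must show that $W(x_n)\to\infty$ when $S\neq\emptyset$. If not, then by discreteness of $v$ there are three terms $x,y,z$ of the sequence at which $W$ takes the same value $w>0$. All members of $V_R$ are non-archimedean, so $W\leq w$ at each of their pairwise sums. Since $|2|_v=1$ and
\[
 2x=(x+y)+(x+z)-(y+z),
\]
we have $W=w$ at one of these sums. But $W(xy)=2w$ and $d_\R(w)\neq d_\R(2w)$, contradicting homogeneity.

By~\eqref{eq:house} and the triangle inequality, $|2^{W(x_n+x_m)}-2^{W(x_m)}|\leq2^{W(x_n)}$. Together with $W(x_m)\to\infty$, this gives (b). Finally, (c) holds because $x_m\to0$ and $x_n\neq0$.
\end{proof}

\begin{theorem}\label{thm:bounded}
There is a finite colouring of $\CC$ such that $\{x+y,\,xy\mid x,y\in X,\ x\neq y\}$ is not monochromatic for any bounded infinite $X\subseteq\CC$.
\end{theorem}

\begin{proof}
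Using Proposition~\ref{prop:countable}, define a family $\Theta^2$ by $\theta^2_k(x)=\theta_{K,\chi}(x)$, where $K=K_{S(x)}$ and $\chi$ is the restriction of $\chi_k$ to $K^\times$. Let $c$ be the product of the six colourings
\[
 c_0,\qquad c_{\Theta^0},\qquad c_{\Theta^1},\qquad c_{\Theta^2},\qquad d_\R\circ W,\qquad c_{W,|\cdot|}.
\]
A counterexample $X$ would contain a bounded $c$-homogeneous sequence $(x_n)$. By Lemma~\ref{lem:normal} we may assume that it is normal. We may also assume that its supports are either pairwise distinct or all equal. The first alternative is impossible by Corollary~\ref{cor:moving} and Lemma~\ref{lem:track}.

So all the $x_n$ have the same support $S$, and they lie in $K_S$. By Lemma~\ref{lem:nocancel} and~\eqref{eq:supports}, we may assume that their pairwise sums and products have support $S$ too. If each finitely generated subring of $K_S$ contains only finitely many terms, then $\Theta^2$ tracks the sequence, by Proposition~\ref{prop:countable} with $a=b=x_0$. This contradicts Lemma~\ref{lem:track}. Otherwise some subsequence lies in a finitely generated subring of $K_S$, and Lemma~\ref{lem:ring} contradicts Lemma~\ref{lem:compare}.
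\end{proof}

\section{Colourings that rule out every infinite set}

It remains to consider sequences with $|x_n|\to\infty$. Every such sequence satisfies conditions (a) and (b) of Lemma~\ref{lem:compare} with $\ell$ in the role of $W$, so our only task is to force condition (c) for a suitable $g$. We do this first in $\CC$, using longer sums, and then in $\Q$, using sums of at most two terms.

\begin{lemma}\label{lem:arc}
Let $(u_m)$ be a sequence in $\T$. If all the sums $\sum_{m\in F}u_m$, for finite non-empty $F$, lie in one closed arc of length $1/4$, then $u_m\to0$.
\end{lemma}

\begin{proof}
Let $u$ be the limit of a subsequence. For each $j\geq1$, the point $ju$ is a limit of sums of $j$ terms, so it lies in the arc. Hence $\|ju\|=\|(j+1)u-u\|\leq1/4$ for all $j\geq1$. If $u\neq0$, the least $j$ with $j\|u\|>1/4$ has $j\|u\|\leq1/2$, and then $\|ju\|>1/4$. So $u=0$, and compactness finishes the proof.
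\end{proof}

\begin{theorem}\label{thm:main}
There is a finite colouring of $\CC$ such that $\FS(X)\cup\{xy\mid x,y\in X,\ x\neq y\}$ is not monochromatic for any infinite $X\subseteq\CC$.
\end{theorem}

\begin{proof}
As a vector space over $\Q$, the field $\CC$ is isomorphic to a linear complement of $\Q$ in $\R$. Composing such an isomorphism with the quotient map, we get an injective additive homomorphism $h\colon\CC\to\T$. Put
\[
 g(x)=\|h(x)\|\qquad\text{and}\qquad q(x)=h(x^2/2).
\]
Cut $\T$ into eight arcs of length $1/8$, and let $c'(x)$ record which arcs contain $h(x)$ and $q(x)$. Our colouring is the product of $c'$, $c_{\ell,g}$ and the colouring from Theorem~\ref{thm:bounded}.

Suppose that $X$ is a counterexample. By Theorem~\ref{thm:bounded} it is unbounded, so it contains a homogeneous sequence $(x_n)$ with $|x_n|\to\infty$. All finite sums of $(h(x_m))$ lie in one of the arcs, so $h(x_m)\to0$ by Lemma~\ref{lem:arc}. Fix $n$. Since $h$ is injective,
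\[
 \lim_m g(x_n+x_m)=\|h(x_n)\|>0.
\]
Now let $F$ be a finite non-empty set of indices greater than $n$, and let $w=\sum_{m\in F}x_m$. Then
\[
 \sum_{m\in F}h(x_nx_m)=h(x_nw)=q(x_n+w)-q(w)-q(x_n).
\]
Both $w$ and $x_n+w$ belong to $\FS(X)$, so the right-hand side is within $1/8$ of the fixed point $-q(x_n)$. By Lemma~\ref{lem:arc} again, $\lim_m g(x_nx_m)=0$. Thus $(x_n)$ satisfies (a)--(c) for $\ell$ and $g$, contradicting Lemma~\ref{lem:compare}.
\end{proof}

Every field of characteristic $0$ and cardinality at most $2^{\aleph_0}$ embeds in $\CC$, so we obtain the announced solution.

\begin{corollary}
Let $K$ be $\Q$, $\R$, or any other field of characteristic $0$ and cardinality at most $2^{\aleph_0}$. There is a finite colouring of $K$ such that $\FS(X)\cup\FP(X)$ is not monochromatic for any infinite $X\subseteq K$.\hfill$\square$
\end{corollary}

By~\cite{BHL}, no such colouring of $\R$ can be measurable. Over $\Q$, divisibility can take the place of the long sums.

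\begin{theorem}\label{thm:rationals}
There is a finite colouring of $\Q$ such that $X\cup\{x+y,\,xy\mid x,y\in X,\ x\neq y\}$ is not monochromatic for any infinite $X\subseteq\Q$.
\end{theorem}

\begin{proof}
Let $M_j=1\cdot3\cdots(2j+1)$ for $j\geq0$. Doubling permutes the non-zero residues modulo $M_j$ without fixed points. So these residues have a colouring $\gamma_j$, with colours $0,1,2$, such that $\gamma_j(r)\neq\gamma_j(2r)$ for all $r$. For a non-zero integer $a$, let $j$ be least with $M_j\nmid a$, and put $\gamma(a)=\gamma_j(a\bmod M_j)$; let $\gamma(0)=0$. Define $g(x)=2^{-\Lambda(\operatorname{Re}x)}$. We colour $\Q$ by the product of $e$, $x\mapsto\gamma(\near{x})$, $c_{\ell,g}$ and the colouring from Theorem~\ref{thm:bounded}.

As before, a counterexample $X$ contains a homogeneous sequence with $|x_n|\to\infty$, and now its terms have the same colour as its pairwise sums. By Lemma~\ref{lem:separate} with $t_n=t_n'=x_n$, we have $\|x_n\|\to0$, and we may assume that $(x_n)$ is separated.

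We claim that each $M_j$ divides $\near{x_m}$ for all large $m$. Otherwise, take the least $j$ for which this fails; note that $j\geq1$. There are $n<m$ such that $\near{x_n}$ and $\near{x_m}$ are divisible by $M_{j-1}$ and have the same non-zero residue $r$ modulo $M_j$. Then $\near{x_n+x_m}=\near{x_n}+\near{x_m}$ is divisible by $M_{j-1}$ and has the non-zero residue $2r$. So
\[
 \gamma(\near{x_n+x_m})=\gamma_j(2r)\neq\gamma_j(r)=\gamma(\near{x_n}),
\]
a contradiction. Since also $\Lambda(x_m)\to\infty$, every positive integer divides $\near{x_m}$ for all large $m$.

Fix $n$. For large $m$, the number $x_n\near{x_m}$ is a non-zero integer, and its distance from $x_nx_m$ is $|x_n|\,\|x_m\|$, which tends to $0$. Hence $\Lambda(x_nx_m)=\lambda(x_n\near{x_m})$ for large $m$, and this tends to infinity. On the other hand, $\Lambda(x_n+x_m)=\Lambda(x_n)$ for $m>n$, by~\eqref{eq:separated}. So $(x_n)$ satisfies (a)--(c) for $\ell$ and $g$, contradicting Lemma~\ref{lem:compare}.
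\end{proof}

For unbounded sets, our proofs use more than pairwise sums and products: longer sums in $\CC$, and the elements of $X$ themselves in $\Q$. We do not know whether this can be avoided.

\begin{question}
Does Theorem~\ref{thm:bounded} remain true without the word ``bounded''? Does it at least remain true for arbitrary infinite subsets of $\Q$?
\end{question}

\end{document}
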